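# Automorphism groups of acylindrically hyperbolic groups: a criterion and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finitely generated group $G$ act acylindrically, non-elementarily and cocompactly on a hyperbolic graph. We prove that $\mathrm{Aut}(G)$ is acylindrically hyperbolic if automorphisms send vertex stabilisers to elliptic subgroups. This extends theorems of Genevois and Genevois–Horbez beyond relative hyperbolicity, and it covers all acylindrically hyperbolic Coxeter groups. We also construct a 2-generated acylindrically hyperbolic group whose automorphism group is not acylindrically hyperbolic. This answers a question of Genevois and shows that cocompactness cannot be omitted.

## 1. Introduction

### Known results

Genevois [Ge1] proved that $\mathrm{Aut}(G)$ is acylindrically hyperbolic for every one-ended hyperbolic group $G$. He asked whether the same holds for every finitely generated acylindrically hyperbolic group [Ge1, Question 1.1].

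The strongest general results so far are due to Genevois and Horbez [GH]:

- $\mathrm{Aut}(G)$ is acylindrically hyperbolic if $G$ is finitely generated and has infinitely many ends.
- $\mathrm{Aut}(G,\mathcal P)$ is acylindrically hyperbolic if $G$ is not virtually cyclic and is hyperbolic relative to a finite family $\mathcal P$ of finitely generated proper subgroups.

There are also positive answers for particular families. These include many graph products [Ge2, EH] and, by recent work of Soroko [So], infinite irreducible non-affine Coxeter groups that are strongly rigid. To my knowledge, the general question has remained open.

### New results

A group is *two-ended* if it is infinite and virtually cyclic.

**Theorem A.** *Let a finitely generated group $G$ act acylindrically and non-elementarily on a connected hyperbolic graph $X$, with finitely many orbits of edges. Let $\mathrm{Inn}(G)\le A\le \mathrm{Aut}(G)$. Suppose that $\varphi(G_v)$ has bounded orbits in $X$ for every $\varphi\in A$ and every vertex $v$. Then $A$ is acylindrically hyperbolic.*

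*In particular, $\mathrm{Aut}(G)$ is acylindrically hyperbolic if each vertex stabiliser lies in a subgroup that is neither two-ended nor acylindrically hyperbolic.*

For a locally finite Cayley graph, this is the theorem on hyperbolic groups. For the coned-off Cayley graph of a relatively hyperbolic group, where the action is acylindrical [Os, Proposition 5.2], it gives the theorem on $\mathrm{Aut}(G,\mathcal P)$. Theorem A requires neither fineness of $X$ nor finite edge stabilisers, so it also applies to many groups that are not relatively hyperbolic.

**Corollary 1.1.** *Let $G$ be an acylindrically hyperbolic group in one of the following classes:*

1. *Coxeter groups of finite rank;*
2. *two-dimensional Artin groups of hyperbolic type;*
3. *hierarchically hyperbolic groups whose standard product regions are cobounded under their stabilisers, such as fundamental groups of compact special cube complexes.*

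*Then $\mathrm{Aut}(G)$ is acylindrically hyperbolic. So is $\mathrm{Aut}(G')$ whenever $G'$ contains $G$ with finite index.*

It follows that, for an infinite Coxeter group $W$ of finite rank, $\mathrm{Aut}(W)$ is acylindrically hyperbolic if and only if $W$ is. This answers a question of Fournier-Facio recorded in [So, §4]. The Coxeter case uses the preprint [CCT].

Our second main result answers Genevois's question in the negative.

**Theorem B.** *There exist a 2-generated torsion-free acylindrically hyperbolic group $G$ and $\alpha,\beta\in\mathrm{Aut}(G)$ such that every element of $G$ has the form*
$$u^{-1}\alpha(u)\,v^{-1}\beta(v),\qquad u,v\in G.$$
*Consequently, $G$ has no non-zero $\mathrm{Aut}(G)$-invariant homogeneous quasimorphism, and $\mathrm{Aut}(G)$ is not acylindrically hyperbolic.*

Every acylindrically hyperbolic group acts acylindrically and non-elementarily on a hyperbolic Cayley graph [Os, Theorem 1.2]. Theorem A therefore becomes false if "finitely many orbits of edges" is replaced by "one orbit of vertices", even when all vertex stabilisers are trivial.

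On the way to Theorem A we prove a criterion with no hyperbolicity assumption.

**Theorem C.** *Let $G$ be finitely generated and not virtually cyclic. If $G$ splits non-trivially over a two-ended subgroup that has finite index in its commensurator, then $\mathrm{Aut}(G)$ is acylindrically hyperbolic.*

The proofs of Theorems A and C use two of the earlier results: [Ge1] for virtual surface groups, and [GH] for groups with infinitely many ends. The proof of Theorem B, in Section 7, is independent of Sections 3–6.

## 2. Preliminaries

Hyperbolic spaces are geodesic. Finite groups count as virtually cyclic. We write $\iota(g)$ for conjugation by $g$, and $S$ for a finite symmetric generating set of $G$.

An action is *acylindrical* if for every $\varepsilon$ there are $R,N$ such that, whenever $d(x,y)\ge R$, at most $N$ elements move both $x$ and $y$ by at most $\varepsilon$. A loxodromic element $g$ is *WPD* if, for some (equivalently, every) point $x$ and every $\varepsilon$, there is $M$ such that only finitely many elements move both $x$ and $g^Mx$ by at most $\varepsilon$.

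We use the following facts from [Os, Theorems 1.1 and 1.2, §§6–7].

- **(O1)** A group acting acylindrically on a hyperbolic space is elliptic (has bounded orbits), or is two-ended, or acts non-elementarily.
- **(O2)** A group that is not virtually cyclic and has a loxodromic WPD element on a hyperbolic space is acylindrically hyperbolic.
- **(O3)** In a non-elementary acylindrical action, every infinite commensurated subgroup acts non-elementarily. In particular, this holds for infinite normal subgroups, and the commensurator of a two-ended subgroup is never acylindrically hyperbolic.
- **(O4)** In an acylindrical action, two loxodromic elements have equal or disjoint pairs of endpoints. In the second case they are called *independent*, and the pointwise stabiliser of the four endpoints is finite.

Call a group *a-elliptic* if it is neither two-ended nor acylindrically hyperbolic. By (O1), such a group is elliptic in every acylindrical action on a hyperbolic space. The last sentence of Theorem A thus follows from the first part.

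We also use a standard consequence of the thinness of quadrilaterals in a $\delta$-hyperbolic space.

- **(H)** There is $\kappa=\kappa(\delta)$ with the following property. If an isometry $f$ moves both endpoints of a geodesic $\gamma:[0,\ell]\to X$ by at most $\varepsilon$, then there is $\tau\in[-\varepsilon,\varepsilon]$ such that $d(f\gamma(t),\gamma(t+\tau))\le\kappa$ whenever $2\varepsilon+\kappa\le t\le \ell-2\varepsilon-\kappa$.

**Lemma 2.1.** *Let $G$ act acylindrically on a hyperbolic space $X$. There are constants $N,c$ such that, for every elliptic subgroup $P$, there is $p\in X$ with $\operatorname{diam}(Pp)\le c$ and*
$$\max_{h\in F}d(x,hx)\ge 2d(x,p)-c$$
*for all $x\in X$ and all subsets $F\subseteq P$ with $|F|=N+1$.*

*Proof.* A quasi-centre $p$ of a bounded orbit satisfies $\operatorname{diam}(Pp)\le c_0(\delta)$. Suppose that $h\in P$ and that the Gromov product $(x\mid hx)_p$ is at least $R$. By thinness of triangles, $h$ moves the point of $[p,x]$ at distance $R$ from $p$ by at most some $c_1(\delta)\ge c_0$, which does not depend on $R$.

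Take $R,N$ from acylindricity with $\varepsilon=c_1$. Then some $h\in F$ satisfies $(x\mid hx)_p<R$. For this element, $d(x,hx)\ge 2d(x,p)-c_0-2R$. ∎

## 3. An invariant action suffices

**Proposition 3.1.** *Let $G$ be finitely generated and let $\mathrm{Inn}(G)\le A\le\mathrm{Aut}(G)$. Suppose that $A$ acts on a hyperbolic space $X$, and that the action of $G$ through $\iota$ is acylindrical and non-elementary. Then $A$ is acylindrically hyperbolic.*

*Proof.* Fix $x\in X$. Note that $\varphi(g)$ acts on $X$ as $\varphi g\varphi^{-1}$.

**Step 1.** *Let $a\in G$ be loxodromic and let $\varepsilon>0$. There is $n_0\ge1$ such that, for every positive multiple $n$ of $n_0$, every $\varphi\in A$ moving $x$ and $a^nx$ by at most $\varepsilon$ satisfies $\varphi(a^n)=a^n$.*

We use a commutator pigeonhole argument, as in [BF]. By the Morse lemma and thinness of quadrilaterals, such a $\varphi$ moves every $a^ix$ with $0\le i\le n$ by at most some $\varepsilon'$ independent of $n$ and $\varphi$. Choose $j,N$ such that at most $N$ elements of $G$ move both $x$ and $a^jx$ by at most $2\varepsilon'$.

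Suppose $n\ge j+N$. For $0\le i\le N$ and $l\in\{0,j\}$, the element $h_i=a^{-i}\varphi(a^i)\in G$ satisfies
$$d(h_ia^lx,a^lx)\le d(\varphi^{-1}a^lx,a^lx)+d(\varphi a^{i+l}x,a^{i+l}x)\le2\varepsilon'.$$
So two of the $h_i$ coincide, which gives $\varphi(a^r)=a^r$ for some $1\le r\le N$. Take $n_0=(j+N)!$.

**Step 2.** *There are pairwise independent loxodromic elements $a_1,\dots,a_k\in G$, with $k\ge2$, such that only finitely many elements of $A$ fix all their endpoints.*

Take independent loxodromic elements $a,b\in G$, and let $\Lambda$ be the set of their four endpoints. Among the elements $sas^{-1}$ and $sbs^{-1}$ with $s\in S\cup\{1\}$, keep one for each pair of endpoints that occurs. By (O4), the elements kept are pairwise independent.

Suppose that $\varphi$ fixes all their endpoints. It then fixes $\Lambda$ and every $s\Lambda$ pointwise, so $s^{-1}\varphi(s)\in G$ fixes $\Lambda$ pointwise. By (O4) there are finitely many possibilities for each $\varphi(s)$, and hence for $\varphi$.

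**Step 3.** Put $g=a_1^n\cdots a_k^n$. The bi-infinite word $\cdots ggg\cdots$ in the letters $a_i$ determines a broken geodesic through the corresponding translates of $x$. By independence, its subpaths within two consecutive syllables are quasi-geodesics with constants independent of $n$. By the local-to-global principle, the same holds for the whole path when $n$ is large.

Thus, for large $n$, the element $g$ is loxodromic, and each finite subpath lies within distance $D$ of any geodesic joining its endpoints, where $D$ is independent of $n$. Put $\varepsilon_0=2\kappa+1+2D$. Fix a large $n$ for which Step 1 applies to every $a_i$ with $\varepsilon=\varepsilon_0$.

Suppose that $\iota(g)$ is not WPD for $A$. Then there is $\varepsilon$ such that, for every $M$, infinitely many elements of $A$ move both ends of $\gamma=[g^{-M}x,g^Mx]$ by at most $\varepsilon$. Take $M$ so large that the points
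$$x,\quad a_1^nx,\quad a_1^na_2^nx,\quad\dots,\quad gx$$
lie within $D$ of the part of $\gamma$ to which (H) applies. Among these elements of $A$, there are infinitely many distinct $\varphi_0,\varphi_1,\dots$ whose shifts $\tau$ differ pairwise by at most $1$. Each $\psi=\varphi_0^{-1}\varphi_j$ then moves all the displayed points by at most $\varepsilon_0$.

Step 1 gives $\psi(a_1^n)=a_1^n$. Hence $\psi$ commutes with $\iota(a_1^n)$, and so it moves $x$ and $a_2^nx$ by at most $\varepsilon_0$. Step 1 now gives $\psi(a_2^n)=a_2^n$. Continuing, we find that $\psi$ fixes every $a_i^n$, and hence the endpoints of every $a_i$. There are infinitely many such $\psi$, contradicting Step 2.

So $\iota(g)$ is WPD. Since $A$ contains independent loxodromic elements, it is not virtually cyclic, and (O2) applies. ∎

## 4. Proof of Theorem C

Let $\mathcal A$ be the family of virtually cyclic subgroups of $G$, and let $\mathcal H$ be any family of subgroups. An *$(\mathcal A,\mathcal H)$-tree* is a minimal simplicial $G$-tree without inversions, with edge stabilisers in $\mathcal A$, in which all members of $\mathcal H$ are elliptic. A *deformation space* consists of all such trees with a given family of elliptic subgroups. We use the following theorem of Guirardel and Levitt [GL2, §8.1].

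> Let $G$ be finitely generated. Suppose that there are $k,K'$ such that every deformation space contains a tree in which segments of length greater than $k$ have pointwise stabiliser of order at most $K'$. Then the JSJ deformation space over $\mathcal A$ relative to $\mathcal H$ exists. Its flexible vertex groups (those not elliptic in every $(\mathcal A,\mathcal H)$-tree) map with finite kernel onto fundamental groups of compact hyperbolic 2-orbifolds.

By [GH, Theorem 1.1] we may assume that $G$ is one-ended. All edge stabilisers of $(\mathcal A,\mathcal H)$-trees are then two-ended.

A *cylinder* of such a tree is the union of all edges whose stabilisers lie in a given commensurability class [GL1]. Cylinders are subtrees, and two distinct cylinders share at most one vertex. The stabiliser of the cylinder containing an edge $e$ is $\mathrm{Comm}(G_e)$. Moreover:

$(\ast)$ *A non-degenerate segment fixed by an infinite subgroup lies in one cylinder.*

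Let $T_0$ be the Bass–Serre tree of the given one-edge splitting, and let $C$ be its edge group. Let $K$ be the largest order of a finite subgroup of $C$. Let $\mathcal H$ consist of:

- the commensurators $\mathrm{Comm}(D)$, with $D$ two-ended, that are not virtually cyclic;
- for each finite subgroup $F$ with $|F|>2K$, the subgroup $H_F$ generated by all virtually cyclic subgroups containing $F$.

This family is $\mathrm{Aut}(G)$-invariant.

**Claim 1.** *$T_0$ is an $(\mathcal A,\mathcal H)$-tree.*

Each cylinder of $T_0$ has $[\mathrm{Comm}(C):C]<\infty$ edges. Let $D$ be two-ended, and let $d\in D$ have infinite order. If $d$ is elliptic, then $\bigcup_{n\ge1}\mathrm{Fix}(d^n)$ is $\mathrm{Comm}(D)$-invariant, and it is bounded by $(\ast)$. So $\mathrm{Comm}(D)$ is elliptic. If $d$ is loxodromic, then $\mathrm{Comm}(D)$ preserves its axis, whose pointwise stabiliser is finite by $(\ast)$. So $\mathrm{Comm}(D)$ is virtually cyclic.

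A finite subgroup $F$ with $|F|>2K$ fixes exactly one vertex $v$. It preserves no line, since otherwise a subgroup of index at most $2$ would fix an edge. Every virtually cyclic subgroup containing $F$ is therefore elliptic, and so fixes $v$. Hence $H_F$ fixes $v$. This proves Claim 1.

**Claim 2.** *In every $(\mathcal A,\mathcal H)$-tree $T$:*

*(a) the stabiliser of each cylinder fixes a vertex of that cylinder;*

*(b) a segment containing edges of three distinct cylinders has pointwise stabiliser of order at most $2K$.*

For (a), the group $\mathrm{Comm}(G_e)$ either contains $G_e$ with finite index or belongs to $\mathcal H$. In both cases it is elliptic, so it fixes a vertex in every invariant subtree.

For (b), let $e_1,e_2,e_3$ be edges of the segment, in this order, lying in distinct cylinders $Y_1,Y_2,Y_3$. The stabiliser $F$ of the segment lies in the finite group $G_{e_1}\cap G_{e_3}$. Suppose $|F|>2K$. Then $H_F$ fixes a vertex $w$ and contains both $G_{e_1}$ and $G_{e_3}$. By $(\ast)$, $w\in Y_1\cap Y_3$. So $Y_1\cup Y_3$ is a subtree, and it must contain $e_2$, a contradiction. This proves Claim 2.

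Given $T$, choose equivariantly a vertex $v_Y$ in each cylinder $Y$, using (a). Replace $Y$ by the star joining $v_Y$ to all the other vertices of $Y$. The resulting tree has the same vertex set as $T$, and hence the same elliptic subgroups. Its edge stabilisers fix non-degenerate segments of $T$, so they lie in $\mathcal A$. A segment of length at least $5$ crosses at least three stars, so by (b) its stabiliser has order at most $2K$. Passing to the minimal subtree, we see that the quoted theorem applies.

Let $\mathcal D$ be the resulting JSJ deformation space. It is $\mathrm{Aut}(G)$-invariant, because $\mathcal A$ and $\mathcal H$ are.

If $\mathcal D$ is trivial, then $G$ is itself a vertex group, and it is flexible by Claim 1. So $G$ is a one-ended hyperbolic group, and [Ge1] applies.

Otherwise, take $T\in\mathcal D$ and consider its *tree of cylinders* $T_c$. This is the incidence tree between the cylinders of $T$ and the vertices of $T$ lying in at least two cylinders. By (a), its vertex stabilisers are elliptic in $T$, so $G$ is not elliptic in $T_c$. By (b), its segments of length at least $7$ have stabiliser of order at most $2K$. The action of $G$ on $T_c$ is therefore acylindrical, and it is non-elementary by (O1).

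The tree $T_c$ is minimal and depends only on $\mathcal D$ [GL1, Theorem 1 and §4]. So each $\varphi\in\mathrm{Aut}(G)$ is realised by a $\varphi$-equivariant automorphism of $T_c$. This automorphism is unique, because an isometry commuting with a minimal non-elementary action on a tree is trivial [GH, Lemma 2.1]. We obtain an action of $\mathrm{Aut}(G)$ on $T_c$ in which $\iota(g)$ acts as $g$. Proposition 3.1 completes the proof. ∎

## 5. Automorphisms with unbounded displacement

For an action of $G$ on $X$ and $\varphi\in\mathrm{Aut}(G)$, put
$$\lambda(\varphi)=\inf_{x\in X}\max_{s\in S}d(x,\varphi(s)x).$$

**Proposition 5.1.** *Let a finitely generated group $G$ act acylindrically and non-elementarily on a hyperbolic space $X$. If $\lambda$ is unbounded, then $\mathrm{Aut}(G)$ is acylindrically hyperbolic.*

We use the Bestvina–Paulin limiting argument, which Groves and Hull developed for acylindrical actions [GrH].

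*Proof.* By Theorem C and [GH, Theorem 1.1], it suffices to split $G$ over a finite subgroup, or over a two-ended subgroup with two-ended commensurator.

Choose $\varphi_n$ with $\lambda_n=\lambda(\varphi_n)\to\infty$, and points $o_n$ realising $\lambda_n$ up to an error of $1$. Let $\omega$ be a non-principal ultrafilter. The ultralimit $X_\omega$ of $(X,d/\lambda_n,o_n)$ is an $\mathbb R$-tree. The group $G$ acts on it by $g(x_n)=(\varphi_n(g)x_n)$, with no global fixed point. Let $T$ be the minimal invariant subtree, and let $N$ be as in Lemma 2.1.

**(i)** *If $P\le G$ has more than $N$ elements and every $\varphi_n(P)$ is elliptic in $X$, then $P$ fixes exactly one point of $X_\omega$.*

Fix $F\subseteq P$ with $|F|=N+1$. Let $p_n$ be the point given by Lemma 2.1 for $\varphi_n(P)$. Applying the lemma to $\varphi_n(F)$ at $o_n$ gives $d(o_n,p_n)=O(\lambda_n)$. So $p=(p_n)$ is a point of $X_\omega$, and $P$ fixes it. In the limit, $\max_{h\in F}d(x,hx)\ge2d(x,p)$ for all $x\in X_\omega$. This gives uniqueness.

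**(ii)** *A two-ended subgroup $D$ whose commensurator is not two-ended fixes exactly one point of $X_\omega$.*

Indeed, $\mathrm{Comm}(D)$ is a-elliptic by (O3). So every $\varphi_n(D)$ is elliptic, and (i) applies.

**(iii)** *The pointwise stabiliser $Z$ of a non-degenerate arc either has order at most $N$, or is two-ended with two-ended commensurator.*

Approximate the arc by geodesics $\gamma_n$. For $h\in Z$, the element $\varphi_n(h)$ moves the ends of $\gamma_n$ by $o(\lambda_n)$ along $\omega$. By (H), for $h,h'\in Z$ and $\omega$-almost all $n$, the commutator $\varphi_n([h,h'])$ moves the two trisection points of $\gamma_n$ by at most $4\kappa$. Since the $\varphi_n$ are injective, acylindricity shows that $Z$ has only finitely many commutators.

Thus $Z$ contains no non-abelian free group, so it is not acylindrically hyperbolic. If it is not two-ended, then it is a-elliptic, and (i) gives $|Z|\le N$. If it is two-ended, then (ii) shows that its commensurator is two-ended.

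By (iii), arc stabilisers are finitely generated and satisfy the ascending chain condition. None is conjugate to a proper subgroup of itself: in the infinite case the conjugator lies in the commensurator, and we can compare indices there. Under these conditions, Guirardel's version of the Rips machine [Gu, Theorem 5.1] gives two alternatives.

The first is that $G$ splits over the pointwise stabiliser of an arc or of an infinite tripod. Then we are done by (iii).

The second is that $T$ decomposes as a graph of actions, in which each vertex action $G_v\curvearrowright Y_v$ has one of three types:

- *simplicial*;
- *axial*: $Y_v$ is a line with dense orbits;
- *Seifert*: modulo its kernel, the action is dual to an arational measured foliation on a compact 2-orbifold.

If some non-degenerate $Y_v$ is simplicial, then $G$ splits over the stabiliser of one of its edges, and we are done by (iii).

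Otherwise, take a non-simplicial $Y_v$. The group $G_v$ is not virtually cyclic and fixes no point of $X_\omega$. By (i), it is acylindrically hyperbolic. The kernel of its action on $Y_v$ is virtually cyclic by (iii), and hence finite by (O3). It follows that the action is of Seifert type and that the orbifold is hyperbolic.

An orbifold carrying an arational foliation contains an essential simple closed geodesic. This geodesic defines a splitting of $G_v$ over a two-ended subgroup $D$. The incident edge groups fix points of $Y_v$, so they are finite or peripheral, and the splitting extends to $G$. By arationality, $D$ contains an element acting loxodromically on $Y_v$. By (ii), its commensurator is two-ended. ∎

## 6. Proofs of Theorem A and Corollary 1.1

*Proof of Theorem A.* Let $P_1,\dots,P_k$ represent the conjugacy classes of infinite vertex stabilisers, and put $Y=S\cup P_1\cup\dots\cup P_k$. There are finitely many orbits of edges, so the Švarc–Milnor argument shows that $X$ is equivariantly quasi-isometric to $\mathrm{Cay}(G,Y)$. We replace $X$ by this Cayley graph.

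Suppose first that $\lambda$ is unbounded on $A$. Then $\mathrm{Aut}(G)$ has a non-elementary acylindrical action, by Proposition 5.1. By (O3), the infinite normal subgroup $\mathrm{Inn}(G)$ acts non-elementarily, and therefore so does $A$.

Now suppose that $\lambda$ is bounded on $A$. Call $f:G\to G$ a *$(\varphi,L)$-map* if it is $L$-Lipschitz for $d=d_Y$ and satisfies $f(gx)=\varphi(g)f(x)$ for all $g,x$. The composition of a $(\varphi,L)$-map with a $(\psi,L')$-map is a $(\varphi\psi,LL')$-map. Left multiplication by $g$ is an $(\iota(g),1)$-map.

**(a)** *There is $L\ge1$ such that every $\varphi\in A$ has a $(\varphi,L)$-map $f_\varphi$.*

Choose $x_\varphi\in G$ moved by at most $D$ under $\varphi(S)$, with $D$ independent of $\varphi$. Let $N,c$ be as in Lemma 2.1. Fix $N+1$ elements of each $P_i$, and let $r$ bound their $S$-lengths.

By hypothesis, $\varphi(P_i)$ is elliptic. The point $p$ that the lemma associates with it satisfies $2d(x_\varphi,p)\le rD+c$. Hence every element of $\varphi(P_i)$ moves $x_\varphi$ by at most $rD+2c$. So the maps $f_\varphi(g)=\varphi(g)x_\varphi$ are uniformly Lipschitz.

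**(b)** *For each $L'$ there is $B(L')$ such that, for every $\varphi\in A$, any two $(\varphi,L')$-maps $f,f'$ are at distance at most $B(L')$.*

By equivariance, $d(f(g),f'(g))$ does not depend on $g$. If $\varphi=\mathrm{id}$, then $f(1)$ and $f'(1)$ lie in
$$\{z: d(z,sz)\le L'\text{ for all }s\in S\}.$$
This set is bounded, since it lies in a bounded neighbourhood of each of two independent quasi-axes. For general $\varphi$, apply this case to the $(\mathrm{id},LL')$-maps $f\circ f_{\varphi^{-1}}$ and $f'\circ f_{\varphi^{-1}}$. This proves (b).

Let $\Omega$ be the set of those $\psi\in A$ that have a $(\psi,L)$-map $f$ with $d(1,f(1))\le1$. Then $\iota(Y)\subseteq\Omega$, and $\iota(f_\varphi(1))^{-1}\varphi\in\Omega$ for all $\varphi\in A$. So $\Omega$ generates $A$, and
$$\iota:(G,d_Y)\longrightarrow(A,d_\Omega)$$
is $1$-Lipschitz with $1$-dense image.

Put $\pi(\varphi)=f_\varphi(1)$. By (b), for $\varphi\in A$, $\psi\in\Omega$ and $g\in G$,
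$$d(\pi(\varphi\psi),\pi(\varphi))\le B(L^2)+L,\qquad d(\pi(\iota(g)),g)\le B(L).$$
Thus $\pi$ is a Lipschitz coarse inverse of $\iota$, and $\iota$ is a $G$-equivariant quasi-isometry. Consequently $\mathrm{Cay}(A,\Omega)$ is hyperbolic, and $G$ acts on it acylindrically and non-elementarily. Proposition 3.1 completes the proof. ∎

*Proof of Corollary 1.1.* By [GH] we may assume that $G$ is one-ended. In each case, known results give an acylindrical action on a hyperbolic graph $X$ with finitely many orbits of edges.

1. Cashen, Chu and Tao [CCT] prove that coning off the cosets of the wide special subgroups gives a hyperbolic space with an acylindrical action. A wide special subgroup is a product of two infinite groups, or is virtually $\mathbb Z^n$ with $n\ge2$.
2. Martin and Przytycki [MP] prove that the coned-off Deligne complex is $\mathrm{CAT}(-1)$ and that the action on it is acylindrical. The action is cocompact, and we take the 1-skeleton. The defining graph is connected, so each vertex stabiliser lies in a dihedral parabolic subgroup or in the centraliser of a conjugate of a standard generator. These groups have infinite centre and contain $\mathbb Z^2$.
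3. Abbott, Behrstock and Durham [ABD, §§3 and 5] prove that coning off the standard product regions with two unbounded factors gives a hyperbolic space with an acylindrical action. Under our hypothesis, this amounts to coning off the cosets of finitely many subgroups, each quasi-isometric to a product of two unbounded spaces. Such subgroups have no Morse elements, so they are a-elliptic by [Si]. For compact special groups the hypothesis holds because the product regions form a locally finite invariant family.

In all cases, each vertex stabiliser lies in a subgroup whose finite-index subgroups are all a-elliptic.

Let $G_0\le G$ be a finite-index characteristic subgroup of $G'$. It has a non-elementary acylindrical action on some hyperbolic space $X'$. The vertex stabilisers of $G_0\curvearrowright X$ are elliptic in $X'$. So, with $Y$ defined for $G_0$ as above, an orbit map $(G_0,d_Y)\to X'$ is Lipschitz. Therefore $X$ is unbounded, and $G_0$ acts on it non-elementarily.

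By Theorem A, the image of $\mathrm{Aut}(G')\to\mathrm{Aut}(G_0)$ is acylindrically hyperbolic. If $\varphi$ lies in the kernel, then $g^{-1}\varphi(g)$ lies in the finite group $C_{G'}(G_0)$ for all $g\in G'$. Since $G'$ is finitely generated, the kernel is finite. Hence $\mathrm{Aut}(G')$ is acylindrically hyperbolic. ∎

The converse for Coxeter groups, stated in the introduction, follows from (O3) because Coxeter groups of finite rank have finite centre.

## 7. Proof of Theorem B

We give two presentations of one group. The first is invariant under a free group $Q$ of rank two, and it displays the automorphisms. The second is not $Q$-invariant, but it is a small cancellation presentation over an infinite alphabet with relators of bounded length. The use of small cancellation words to force finite generation goes back to Rips [Ri].

### 7.1 A small cancellation lemma

Put $m=1000$ and
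$$w(x,y)=xy\,xy^2\cdots xy^m.$$
This word has length $501500$.

**Lemma 7.1.** *Let $G=\langle B\mid w(x_j,y_j)=\tau_j,\ j\in J\rangle$, with $B$ infinite. Suppose that:*

- *the sets $\{x_j,y_j\}$ are pairwise distinct two-element subsets of $B$;*
- *each $\tau_j$ is a reduced word of length $1$, $2$ or $3$ involving neither $x_j$ nor $y_j$;*
- *some letter $c\in B$ occurs at most once in each relator, counting occurrences of $c^{-1}$.*

*Then $G$ is torsion-free and acylindrically hyperbolic.*

Gruber and Sisto [GS] prove acylindrical hyperbolicity for much more general small cancellation groups. Our case has a short direct proof.

*Proof.* The relators $r_j=w(x_j,y_j)\tau_j^{-1}$ are cyclically reduced. They are not proper powers, since $x_jy_jx_j$ occurs exactly once in the cyclic word $r_j$.

Let $p$ be a common prefix of two distinct cyclic permutations of relators or their inverses. Delete the at most six positions of $p$ that belong to a $\tau$-part in either word. At most seven subwords remain, each lying in the $w$-part of both words.

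Any subword of $w(x,y)$ of length at least $2m+2$ contains some $xy^ix$ with $i\ge1$. This determines the relator, its orientation and the position in it. So each remaining subword has length at most $2m+1$, and
$$|p|\le7(2m+1)+6=14013<|r_j|/30.$$
The presentation therefore satisfies $C'(1/30)$, and $G$ is torsion-free [LS, Theorem V.10.1].

By Greendlinger's lemma [LS, Theorem V.4.4], every non-empty reduced word representing $1$ contains more than $9/10$ of a cyclic permutation of some $r_j^{\pm1}$. In particular, distinct letters do not commute. Being torsion-free and non-abelian, $G$ is not virtually cyclic.

Let $\nu(U)$ be the number of letters of a word $U$ other than $c^{\pm1}$. Replacing more than $9/10$ of a relator by the inverse of its complement strictly decreases $\nu$. Free reduction does not increase $\nu$. So every word $U$ representing $1$ satisfies
$$\mathrm{Area}(U)\le\nu(U).\tag{1}$$
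The relators have bounded length, so this linear isoperimetric inequality implies that $\mathrm{Cay}(G,B)$ is hyperbolic [BH, Theorem III.H.2.9].

In a van Kampen diagram, each boundary edge either lies on a 2-cell or is traversed twice by the boundary path, in opposite directions. A boundary subpath labelled $c^n$ thus traverses $n$ distinct edges. Also, each 2-cell has at most one edge labelled $c$.

Suppose that $c^n=p$ in $G$, with $n>0$. By (1), the word $c^np^{-1}$ bounds a diagram with at most $|p|$ cells. Every edge of the side $c^n$ lies on a cell or on the side $p^{-1}$. Hence $n\le2|p|$, and $c$ is loxodromic.

Now suppose that $h$ moves both $1$ and $c^n$ by at most $\varepsilon$, where $n>4\varepsilon$. There is a relation $p\,c^n\,p'\,c^{-n}=1$, where $p$ represents $h$ and $|p|,|p'|\le\varepsilon$. By (1), it bounds a diagram with at most $2\varepsilon$ cells. At most $4\varepsilon$ edges of the side $c^n$ lie on cells or on the sides $p,p'$. So one of its edges lies on the side $c^{-n}$.

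This gives $hc^i=c^j$ for some $i,j$. Hence $h=c^l$ for some $l$, and $|l|\le2\varepsilon$ by the previous estimate. So $c$ is WPD, and (O2) applies. ∎

### 7.2 Solving the equations by words of bounded length

Let $Q$ be the free group on $s,t$. Let $g_1,g_2,\dots$ list all reduced words in two variables, and put $M_n=|g_n|+3$. Take generators
$$x_{q,i},\quad u_{n,q},\quad v_{n,q}\qquad(q\in Q,\ i\ge0,\ n\ge1),$$
and write $a_q=x_{q,0}$ and $b_q=x_{q,1}$. Let $E$ be the group with these generators and the relations
$$u_{n,q}^{-1}\,u_{n,qs}\,v_{n,q}^{-1}\,v_{n,qt}=g_n(a_q,b_q)\qquad(n\ge1,\ q\in Q).\tag{R0}$$

The point of the next lemma is that the length bound does not depend on $q$. It is a non-commutative version of the "Ponzi scheme" on a non-amenable graph [BW].

**Lemma 7.2.** *The group $E$ is free, with a basis $\{x_{q,i}\}\sqcup Z$ such that each $u_{n,q}$ and each $v_{n,q}$ is a word of length at most $M_n$ in $Z\cup\{a_p,b_p:p\in Q\}$.*

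*Proof.* Different values of $n$ involve disjoint sets of generators $u,v$, so we may treat each $n$ separately. Write $M=M_n$.

In the Cayley tree of $Q$, assign $u_{n,q}$ to the edge $\{qs^{-1},q\}$ and $v_{n,q}$ to the edge $\{qt^{-1},q\}$. The relation at $q$ has the form
$$e_1e_2e_3e_4=g_n(a_q,b_q),$$
where the $e_i$ are, up to inversion, the generators assigned to the four edges at $q$.

Start with the free group on the $x_{q,i}$. Treat the vertices of the tree in order of non-decreasing distance from $1$. At each vertex, add its relation and those of its four generators that have not yet appeared. We show inductively that the group remains free, that its basis is only enlarged, and that all generators added so far have length at most $M$.

At the vertex $q$, at most one $e_i$ has already appeared, namely the one on the edge towards $1$. So one of the pairs $(e_1,e_2)$ and $(e_3,e_4)$ consists of new generators. Call this pair $(e,e')$. Add the new generators in the other pair to the basis. The relation now reads $ee'=U$, where $U$ is a word in the current basis with
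$$|U|\le |g_n|+M+1=2M-2.$$

Write $U=U'U''$ with $|U'|,|U''|\le M-1$. Adding $e,e'$ subject to $ee'=U$ is the same as adding one free generator $y$ and setting
$$e=U'y,\qquad e'=y^{-1}U''.$$
Both words have length at most $M$, and they use only the permitted letters. This completes the induction. The union of the successive bases is the required basis. ∎

### 7.3 The group

Let $\mathcal L$ be the countable set consisting of the following labels:

- $(r,e)$, for $r\in\{s^{\pm1},t^{\pm1}\}$ and $e\in\{0,1\}$;
- $(\mathsf u,n,j)$ and $(\mathsf v,n,j)$, for $n\ge1$ and $1\le j\le M_n$.

Fix an injection $\sigma:\mathcal L\to\{5,6,\dots\}$, and put
$$W_q(\ell)=w(x_{q,2},x_{q,\sigma(\ell)})\qquad(q\in Q,\ \ell\in\mathcal L).$$
Let $G$ be the quotient of $E$ by the following relations, for all values of the indices:
$$x_{q,i+2}=w(x_{q,i},x_{q,i+1}),\tag{R1}$$
$$x_{qr,e}=W_q(r,e),\tag{R2}$$
$$u_{n,q}=\prod_{j=1}^{M_n}W_q(\mathsf u,n,j),\qquad v_{n,q}=\prod_{j=1}^{M_n}W_q(\mathsf v,n,j).\tag{R3}$$

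**$G$ is 2-generated.** By (R1), the subgroup $G_q=\langle a_q,b_q\rangle$ contains every $x_{q,i}$. By (R3), it contains every $u_{n,q}$ and $v_{n,q}$. By (R2), it contains $G_{qr}$ for $r\in\{s^{\pm1},t^{\pm1}\}$. Hence $G=\langle a_1,b_1\rangle$, where $1$ denotes the identity of $Q$.

**The automorphisms.** The group $Q$ permutes the generators by left multiplication on the index $q$. This permutes the relations (R0)–(R3), so $Q$ acts on $G$ by automorphisms. Let $\alpha$ and $\beta$ be the automorphisms given by $s$ and $t$. Every element of $G$ equals $g_n(a_1,b_1)$ for some $n$, and (R0) gives
$$g_n(a_1,b_1)=u_{n,1}^{-1}\,\alpha(u_{n,1})\,v_{n,1}^{-1}\,\beta(v_{n,1}).\tag{2}$$

**$G$ is torsion-free and acylindrically hyperbolic.** By Lemma 7.2, $G$ has a presentation with generators $\{x_{q,i}\}\sqcup Z$ and relations (R1)–(R3). In it, each relation (R3) takes the form
$$y_1y_2\cdots y_M=W_1W_2\cdots W_M,\qquad M=M_n\ge3.$$
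Here each $y_j$ is either empty, or a letter of $Z\cup\{a_p,b_p:p\in Q\}$, or the inverse of such a letter.

For each such relation, introduce its own new generators $z_1,\dots,z_{M-1}$, and let $z_0$ and $z_M$ be empty words. Replace the relation by
$$W_j=z_{j-1}^{-1}\,y_j\,z_j\qquad(1\le j\le M).\tag{R3$'$}$$
This does not change the group. Indeed, the first $M-1$ equations define $z_1,\dots,z_{M-1}$, and the last is then equivalent to the original relation. Finally, add a generator $c$ and the relation $w(x_{1,2},x_{1,4})=c$.

Every relation now has the form $w(x,y)=\tau$. The pairs $\{x,y\}$ that occur are
$$\{x_{q,i},x_{q,i+1}\},\qquad\{x_{q,2},x_{q,\sigma(\ell)}\},\qquad\{x_{1,2},x_{1,4}\}.$$
They are pairwise distinct, and each is used once. Each $\tau$ is reduced, has length between $1$ and $3$, and involves neither letter of its pair. For (R3$'$), this holds because at least one $z$-letter is present and because $y_j$ involves no $x_{p,i}$ with $i\ge2$. The letter $c$ occurs once in the whole presentation. So Lemma 7.1 applies.

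**$\mathrm{Aut}(G)$ is not acylindrically hyperbolic.** Let $f$ be a homogeneous quasimorphism on $G$, with defect $\Delta$, that is invariant under $\alpha$ and $\beta$. For all $u,v\in G$,
$$f(u^{-1})+f(\alpha(u))+f(v^{-1})+f(\beta(v))=0.$$
By (2), $|f(g)|\le3\Delta$ for every $g\in G$. Homogeneity then gives $f=0$.

Fournier-Facio and Wade [FW, Theorem 5.1] proved that if $G/Z(G)$ is infinite and $\mathrm{Aut}(G)$ is acylindrically hyperbolic, then $G$ has an infinite-dimensional space of $\mathrm{Aut}(G)$-invariant homogeneous quasimorphisms. Our group is acylindrically hyperbolic, so it is infinite with finite centre. Hence $\mathrm{Aut}(G)$ is not acylindrically hyperbolic. This proves Theorem B. ∎

The construction uses infinitely many relations. It does not decide Genevois's question for finitely presented groups.

## References

[ABD] C. Abbott, J. Behrstock, M. Durham, *Largest acylindrical actions and stability in hierarchically hyperbolic groups*, Trans. Amer. Math. Soc. Ser. B 8 (2021).

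[BF] M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BW] J. Block, S. Weinberger, *Aperiodic tilings, positive scalar curvature, and amenability of spaces*, J. Amer. Math. Soc. 5 (1992).

[CCT] C. Cashen, M. Chu, J. Tao, *Hyperbolic models and stability recognition for Coxeter groups*, arXiv:2608.17036.

[EH] A. Escalier, C. Horbez, *Graph products and measure equivalence: classification, rigidity, and quantitative aspects*, arXiv:2401.04635.

[FW] F. Fournier-Facio, R. Wade, *Aut-invariant quasimorphisms on groups*, Trans. Amer. Math. Soc. 376 (2023).

[Ge1] A. Genevois, *Negative curvature in automorphism groups of one-ended hyperbolic groups*, J. Comb. Algebra 3 (2019).

[Ge2] A. Genevois, *Automorphisms of graph products of groups and acylindrical hyperbolicity*, arXiv:1807.00622.

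[GH] A. Genevois, C. Horbez, *Acylindrical hyperbolicity of automorphism groups of infinitely-ended groups*, J. Topol. 14 (2021).

[GL1] V. Guirardel, G. Levitt, *Trees of cylinders and canonical splittings*, Geom. Topol. 15 (2011).

[GL2] V. Guirardel, G. Levitt, *JSJ decompositions of groups*, Astérisque 395 (2017).

[GrH] D. Groves, M. Hull, *Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families*, arXiv:1704.03491.

[GS] D. Gruber, A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, Ann. Inst. Fourier 68 (2018).

[Gu] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).

[LS] R. Lyndon, P. Schupp, *Combinatorial group theory*, Springer, 1977.

[MP] A. Martin, P. Przytycki, *Acylindrical actions for two-dimensional Artin groups of hyperbolic type*, arXiv:1906.03154.

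[Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[Ri] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[Si] A. Sisto, *Quasi-convexity of hyperbolically embedded subgroups*, Math. Z. 283 (2016).

[So] I. Soroko, *Property $R_\infty$ for Artin and Coxeter groups whose outer automorphisms are length-preserving*, arXiv:2610.13904.
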